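\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bound}{2^{O(\sqrt{\log n\cdot\log(f\log n)})}}

\title{Exact Sensitive Distance Oracles\\
with Subpolynomial Update and Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{sensitive distance oracle} preprocesses a weighted directed graph with $n$
nodes, receives one batch of $f$ changes, and then reports exact distances in the
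changed graph. Van den Brand and Saranurak [FOCS'19] gave the first such oracle
for large $f$. Its update and query time are at least linear in $n$ and in the
largest weight. For $f\ge\log n$, no exact oracle of polynomial size with
sublinear update and query time was known, even for undirected unweighted graphs.

We give an oracle with polynomial preprocessing time, whose exponent does not
depend on $f$, and with update and query time
\[
\bound .
\]
This is $n^{o(1)}$ for every batch of $n^{o(1)}$ changes, and it is at most
$n^{\epsilon}\poly(f)$ for every fixed $\epsilon>0$. The oracle works on directed
graphs with arbitrary real weights and no initial negative cycle. It supports edge
insertions, edge and node deletions, and weight changes. It is deterministic and
returns the shortest path itself, which answers two questions of van den Brand and
Saranurak.

On the way we prove a restoration lemma for directed graphs. One can compute in
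polynomial time a family of paths such that, after any $n^{o(1)}$ edge deletions,
every shortest path (with ties broken in a fixed way) is a concatenation of
$n^{o(1)}$ members of the family.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{sensitive distance oracle}\footnote{Other common names are \emph{distance
sensitivity oracle} and \emph{fault-tolerant distance oracle}.} is built on a
weighted directed graph $G$ with $n$ nodes. It then receives a single batch of $f$
changes to $G$, and afterwards it has to report the distance in the changed graph
for any pair of nodes. The costs of these three steps are the \emph{preprocessing},
\emph{update} and \emph{query time}. A \emph{sensitive reachability oracle} only
has to decide whether the distance is finite.

The purpose of such an oracle is to make the cost of a change depend on the size of
the change, and as little as possible on the size of the graph. With polynomial
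preprocessing, $\poly(f,\log n)$ update and query time is possible for directed
reachability \cite{BS19} and for $O(f)$-approximate undirected distances
\cite{CLPR12}. Other problems are hard. For counting the nodes reachable from a
source, the Strong Exponential Time Hypothesis rules out time
$n^{1-\epsilon}\poly(f)$ after polynomial preprocessing \cite{HLNV17}. It was open
whether exact distances face such a linear barrier. We show that they do not.

\paragraph{Sensitive distance oracle.}
For one \cite{DTCR08,BK09} and two \cite{DP09} deletions in a directed graph, there
are oracles of size $\tilde O(n^2)$ with $\tilde O(1)$ query time. Weimann and
Yuster \cite{WY13} handle up to about $\log n/\log\log n$ deletions, with query
time that approaches $n^2$ as $f$ grows. For fixed $f\ge2$, constant query time is
possible after $O(n^{f+2})$ preprocessing \cite{HT26}.

Large batches were first handled by van den Brand and Saranurak \cite{BS19}. For
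integer weights in $[-W,W]$ and any $\mu\in[0,1]$, their Monte Carlo oracle has
$\tilde O(Wn^{\omega+(3-\omega)\mu})$ preprocessing time,
$\tilde O(Wn^{2-\mu}f^2+Wnf^\omega)$ update time and $\tilde O(Wn^{2-\mu}f+Wnf^2)$
query time, where $\omega$ is the exponent of matrix multiplication. For unweighted
graphs, Karczmarz and Sankowski \cite{KS23} improved these bounds to
$\tilde O(n^\omega)$, $\tilde O(nf^{\omega-1})$ and $\tilde O(nf)$.

More is known for edge deletions in \emph{undirected} graphs. Duan and Ren
\cite{DR22} obtain size $O(fn^4)$ and query time $f^{O(f)}$, with $n^{\Omega(f)}$
preprocessing time. Dey and Gupta \cite{DG24} reduce the size to
$O(f^4n^2\log^2(nW))$, with query time $(f\log(nW))^{O(f^2)}$. Both query bounds
exceed $n$ at $f=\log n$. For large $f$, sublinear time was known only with
approximation. The recent oracle of Haeupler, Long, Roeyskoe and Saranurak
\cite{HLRS26} gives an $O(k^4)$-approximation in time $\tilde O(f^5n^{1/k})$.

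We obtain subpolynomial time for exact distances in directed graphs.

\begin{theorem}\label{thm:main}
There is a deterministic data structure with the following operations.
\begin{enumerate}
\item It preprocesses a directed graph with $n$ nodes, real edge weights and no
negative cycle in $n^{O(1)}$ time, and stores $O(n^8)$ words.
\item For any $f$, it processes a batch of $f$ edge insertions, edge deletions,
weight changes and node deletions in $\bound$ time, and reports whether the
updated graph has a negative cycle.
\item If there is none, then it returns the distance in the updated graph from any
node $s$ to any node $t$ in $\bound$ time. It can also output a shortest path, in
$O(1)$ additional time per edge.
\end{enumerate}
All hidden constants are absolute, and $f$ need not be known during preprocessing.
\end{theorem}

The update and query time are $n^{o(1)}$ whenever $f=n^{o(1)}$. Since
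$\sqrt{xy}\le\epsilon x+y/\epsilon$, they are also
$O(n^{\epsilon}f^{O(1/\epsilon)})$ for every fixed $\epsilon>0$. In particular they
stay truly sublinear for batches of size $n^{\delta}$, for some constant
$\delta>0$.

To our knowledge, Theorem~\ref{thm:main} gives the first exact oracle of polynomial
size with sublinear update and query time for $f\ge\log n$, even on undirected
unweighted graphs. Compared with \cite{BS19}, it also removes the factor $W$. The
same paper asks for a deterministic oracle and for an oracle that returns paths,
and ours is both. Duan and Ren \cite{DR22} ask whether their $n^{\Omega(f)}$
preprocessing can be avoided. We avoid it, at the price of $n^{o(1)}$ instead of
constant query time for constant $f$.

The result has two limitations. The preprocessing time is a large polynomial, so
we do not answer the question in \cite{BS19} about sublinear queries after
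\emph{subcubic} preprocessing. Also, the constant in the exponent of the query time
is large, and we have not tried to optimize it. For small weights and $f=n^c$, the
oracles of \cite{BS19,KS23} remain faster unless $c$ is small.

\paragraph{Sensitive reachability oracle.}
The reachability oracle of \cite{BS19} has $O(f^\omega)$ update time and $O(f^2)$
query time, but it is Monte Carlo and returns no path. With all weights equal to
zero, Theorem~\ref{thm:main} gives a deterministic path-reporting oracle that takes
$n^{o(1)}$ time for $n^{o(1)}$ changes.

\paragraph{Restoration in directed graphs.}
In an undirected graph, a shortest path after $f$ edge deletions is a concatenation
of at most $f+1$ original shortest paths and $f$ edges. This \emph{restoration
lemma} of Afek et al.~\cite{ABKCM02} underlies the oracles of \cite{DR22,DG24}. It
fails badly in directed graphs.\footnote{Take a path $v_1,\dots,v_n$ with unit
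weights, two more nodes $x,y$, and edges $(v_i,x)$, $(x,y)$, $(y,v_i)$ of weight
zero. After $(x,y)$ is deleted, the long path is a shortest path, although none of
its subpaths was one before.} We show that a version of it holds if the shortest
paths are replaced by a suitable family of polynomial size. Ties between paths are
broken by a fixed rule, given in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:restoration}
Given a directed graph $G$ with real weights and no negative cycle, and an integer
$1\le f\le n^2$, one can compute deterministically in $n^{O(1)}$ time a family
$\cL$ of paths with the following property. For every set $F$ of at most $f$ edges,
every shortest path of $G-F$ is a concatenation of $\bound$ members of $\cL$.
\end{theorem}

\subsection{Technical overview}\label{sec:overview}

This subsection is informal, and the later proofs do not rely on it.

\paragraph{The goal.}
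The main case is the deletion of a set $F$ of $f$ edges. Call a shortest path of
$G-F$ a \emph{replacement path}. From $F$ we want to compute a small set $T$ of
\emph{terminals} with the following property. For every pair $(u,v)$ whose
replacement path has no terminal in its interior, this path can be looked up in a
precomputed table. A query $(s,t)$ then reduces to a shortest path computation on
the small node set $T\cup\{s,t\}$.

\paragraph{Warm up: paths with few edges.}
Suppose that all replacement paths have at most $H$ edges, and fix a parameter $K$.
We call a pair of nodes a \emph{demand}. Given $M$ demands, we process them one by
one. An edge is \emph{congested} once it has been used $M/K$ times. Each demand
receives the shortest path with at most $H$ edges that avoids the edges congested
so far. At most $HK$ edges become congested, and we make their endpoints terminals.
This step is due to Probst Gutenberg and Wulff-Nilsen \cite{PW20}.

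If the stored path of a demand avoids $F$, it is all that we need for this demand.
Otherwise the demand belongs to the set $S_e$ of demands routed through $e$, for
some $e\in F$. The sets $S_e$ are known in advance and have size at most $M/K$. So
we recurse on every $S_e$ during preprocessing, starting from the set of all pairs.
The recursive calls choose further terminals. These create no further demands,
because the root of the recursion already contains every pair. When fewer than $K$
demands remain, we greedily store $f+1$ edge-disjoint paths for each and make all
their nodes terminals.

The recursion tree has depth $k\approx\log_K n^2$. A set $F$ uses only the children
that belong to its own edges, so it reaches about $f^k$ calls. This gives about
$f^{k+1}HK$ terminals, and balancing $f^k$ against $K=n^{2/k}$ explains our time
bound. The tree has size about $n^2H^k$. For $H\approx n$ there are thus two
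problems: too many terminals, and a tree of superpolynomial size.

\paragraph{First technique: tolls.}
All edges of a long path may become congested together. Forbidding a few of them
does not help, as later paths can bypass just those few. We therefore put a
\emph{toll} on each edge, growing exponentially with its load, and route each
demand on the shortest path within a toll budget. Each edge is again used $M/K$
times. The stored path is at least as short as every path of toll at most $1$, and
all tolls together sum to only $O(K\log n)$. Hence any replacement path can be cut
into a few single edges and a few pieces of toll at most $1$, no matter how many
edges it has.

\paragraph{Second technique: sharing the recursive calls.}
To keep the tree small, we cover each $S_e$ by $O(\log n)$ sets from a small common
list, and recurse only on the list. This is impossible for general set systems.
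Here we use that two replacement paths can separate and meet again at most $2f$
times. Indeed, each time this happens, the path that takes the longer route must
have a deleted edge on the shorter one. We call a family of paths with this
property \emph{tame}. We show that $p$ paths from a tame family divide the edges
into only $O(f^3p^3)$ classes. If each stored path consists of a few paths from a
tame family, this yields a list of sets $C_i$ with
$\sum_i|C_i|^{13/4}\le M^{13/4}$. So the tree has polynomial size at every depth.

\paragraph{Putting the techniques together.}
We now need a tame family from which every replacement path can be assembled in few
pieces. We obtain it from the tree itself. Start with the single edges, and build
the tree using concatenations of \emph{two} members of the family. Its stored paths
roughly halve the number of pieces needed. They may not be tame, but whenever two
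of them violate tameness, one is provably not a replacement path and can be
discarded. After $\log n$ rounds we have Theorem~\ref{thm:restoration}. The family
also lets us choose terminals deterministically, since it suffices to hit those of
its members that have a large toll.

\subsection{Comparison with previous works}

\paragraph{Previous sensitive distance oracles.}
The algebraic oracles \cite{BS19,KS23} read distances from polynomials or matrix
powers, and they process $\Omega(n)$ field elements per query. We use no algebra.
Branching on a deleted edge of a stored path is the idea behind the fault-tolerant
trees of Chechik, Cohen, Fiat and Kaplan \cite{CCFK17}. The alternative that either
a stored value is correct or the path visits one of a few known nodes is central
to Duan and Ren \cite{DR22}. Both works recurse on one pair of nodes at a time and
to depth $f$, which causes their exponential dependence on $f$. We recurse on many
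pairs at once and measure progress by their number.

\paragraph{Tools from elsewhere.}
The congestion step of \cite{PW20} comes from dynamic all-pairs shortest paths,
where destroyed paths are recomputed during the update. Our tolls use the
exponential costs of online routing \cite{AAFPW97}. Determining a small set from a
short sequence of elements of $F$ resembles the container method of Kleitman and
Winston \cite{KW82}. We cover the sets $S_e$ by chaining together with Dudley's
packing argument \cite{Dud78}, as is done in discrepancy theory \cite{Mat95}. Our
count of edge classes is related to the counting of branching events for distance
preservers \cite{CE06,Bod17}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and parameters. Section~\ref{sec:walk}
constructs the recursion tree, which we call the walk oracle.
Section~\ref{sec:oracle} uses it to prove Theorem~\ref{thm:restoration} and then
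Theorem~\ref{thm:main}. The count of edge classes is proved in
Appendix~\ref{app:types}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Complexity measures.}
We use a RAM in which a word holds an $O(\log n)$-bit integer or a real number.
Reals are only added and compared. For integer weights in $[-W,W]$, all numbers
used by updates and queries have $O(\log(nW))$ bits. Logarithms are binary unless
written $\ln$.

\paragraph{Graphs, walks and paths.}
Throughout, $G=(V,E,w)$ is a simple directed graph with $n\ge4$ nodes, at least one
edge, and no negative cycle. A \emph{walk} may repeat nodes and edges. A
\emph{path} has at least one edge and repeats no node. A function on the edges is
extended to sets and to walks by summation, counting repeated edges of a walk with
multiplicity. A \emph{demand} is an ordered pair of distinct nodes.

\paragraph{Unique shortest paths.}
Number the edges $e_1,e_2,\dots$ and define the \emph{length} of $e_i$ as the
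triple $\ell(e_i)=(w(e_i),1,2^i)$. Triples are compared lexicographically. The
third coordinate has polynomially many bits and is used only during preprocessing.
Every cycle has positive length, and different paths have different lengths. Hence,
if $u\ne v$ and $u$ reaches $v$ in $G-F$, then there is a unique shortest walk from
$u$ to $v$ in $G-F$. It is a path, which we denote by $\pi_F(u,v)$. Its subpath
from $x$ to $y$ is $\pi_F(x,y)$. A \emph{replacement path} is a path of the form
$\pi_F(u,v)$ with $|F|\le f$. We write $\bot$ for a dummy walk that has no edges
and infinite length.

\paragraph{Parameters.}
We fix an integer $f$ with $1\le f\le 2n^2$ and set
\[
b=\lceil 2\log n\rceil,\qquad A=48fb,\qquad
k=\Big\lceil\sqrt{2\log n/\log A}\,\Big\rceil,\qquad \Gamma=A^k .
\]
Then $\Gamma^k\ge n^2$, and each of $f,b,A,k+1$ is at most $\Gamma$. Moreover
$\log\Gamma\le\sqrt{2\log n\log A}+\log A$ and $\log A=O(\log n)$, so
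\begin{equation}\label{eq:gamma}
\Gamma=\bound\qquad\text{and}\qquad\Gamma=n^{O(1)} .
\end{equation}
Our aim is update and query time $\Gamma^{O(1)}$.

\paragraph{Two facts on orders.}
Every sequence of $t^2+1$ distinct numbers has a monotone subsequence of $t+1$
terms (Erd\H{o}s and Szekeres \cite{ES35}). A finite partial order in which every
chain has at most $t$ elements can be partitioned into at most $t$ antichains
(Mirsky \cite{Mir71}).

\section{Walk Oracle}\label{sec:walk}

We first define the families of paths from which all stored walks are assembled.
We then prove the two lemmas that make up one step of the recursion, and combine
them in Theorem~\ref{thm:walk}. All algorithms are deterministic.

\subsection{Libraries}

A \emph{common sequence} of two paths $P$ and $Q$ is a sequence of distinct edges
$e_0,\dots,e_r$ that occur in this order on both paths, not necessarily
consecutively. Its $i$th \emph{gap} consists of the part of $P$ and the part of $Q$
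strictly between $e_{i-1}$ and $e_i$. The gap is \emph{split} if these parts
differ. If one part is empty, then so is the other, since paths repeat no node. So
the parts of a split gap are two different paths with the same ends, and one is
strictly shorter.

\begin{definition}
A family of paths is \emph{tame} if every common sequence of two of its members has
at most $2f$ split gaps. A \emph{library} is a tame family that is closed under
taking subpaths.
\end{definition}

The set $E$ of single edges is a library. Any family can be turned into a library
without losing a replacement path.

\begin{lemma}\label{lem:filter}
Given a family $\cP$ of paths, one can compute in $\poly(n,|\cP|)$ time a library
with at most $n^2|\cP|$ members that contains every replacement path in $\cP$.
\end{lemma}

\begin{proof}
Let $\cP^*$ be the family of all subpaths of members of $\cP$. Say that $Q$
\emph{beats} $P$ if they have a common sequence with at least $f+1$ gaps in which
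the part of $Q$ is strictly shorter. This can be tested by dynamic programming over
the common edges. We output the members of $\cP^*$ that no member of $\cP^*$ beats.

If two paths have a common sequence with $2f+1$ split gaps, then one beats the
other. So the output is tame. A path that beats a subpath of $P$ also beats $P$, so
the output is closed under subpaths. Finally, suppose that $Q$ beats
$P=\pi_F(u,v)$, where $|F|\le f$. The $f+1$ shorter parts of $Q$ are edge-disjoint,
so one of them avoids $F$. Substituting it into $P$ gives a shorter walk from $u$
to $v$ in $G-F$, a contradiction.
\end{proof}

The \emph{type} of an edge with respect to a family of paths is the set of members
that contain it. We use tameness only through the next lemma, which is proved in
Appendix~\ref{app:types}.

\begin{lemma}\label{lem:types}
With respect to a tame family of at most $p$ paths, where $p\ge1$, the edges have
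at most $(6fp)^3$ different types. The empty type is included in this count, whether
or not it occurs.
\end{lemma}

\subsection{Routing with Tolls}

For the rest of Section~\ref{sec:walk}, fix a library $\cL$ and an integer $g\ge1$.
A \emph{$g$-walk} is a concatenation of at most $g$ members of $\cL$.

\begin{definition}
A \emph{toll} is a function $\tau:E\to\mathbb{R}_{\ge0}$. Let $Q$ be $\bot$ or a
$g$-walk from $u$ to $v$. We call $Q$ \emph{$\tau$-good} for the demand $(u,v)$ if
$\ell(Q)\le\ell(P)$ for every $g$-walk $P$ from $u$ to $v$ with $\tau(P)\le1$.
\end{definition}

We do not require $\tau(Q)\le1$. Hence a $\tau$-good walk is also $\tau'$-good for
every $\tau'\ge\tau$.

\begin{lemma}\label{lem:route}
Let $K\ge1$ be an integer, and let $d_1,\dots,d_M$ be demands, not necessarily
distinct, with $M\ge2Kb$. In $\poly(n,g,|\cL|,M)$ time one can compute a toll
$\tau$ and walks $Q_1,\dots,Q_M$ such that
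\begin{enumerate}
\item every edge lies on at most $M/K$ of the walks,
\item $\tau(E)\le36Kb$, and
\item each $Q_i$ is $\tau$-good for $d_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=M/(2Kb)\ge1$. We process the demands in order. Before step $i$, let $L(e)$
be the number of walks among $Q_1,\dots,Q_{i-1}$ that contain $e$, and put
\[
y(e)=2^{\lfloor L(e)/a\rfloor},\qquad Y=y(E),\qquad
\Phi=\sum_{e\in E}2^{L(e)/a}.
\]
Let $Q_i$ be a shortest $g$-walk for $d_i$ subject to $y(Q_i)\le Y/(6K)$, or $\bot$
if there is none.

\emph{Load.} We have $y(e)\le2^{L(e)/a}\le2y(e)$ and $2^{1/a}-1\le1/a$. So step $i$
increases $\Phi$ by at most $2y(Q_i)/a\le\Phi/(3aK)$. Initially $\Phi=|E|\le2^b$.
Since $\exp(2/3)<2$, at all times
\[
Y\le\Phi\le2^b\exp\Big(\frac{M}{3aK}\Big)=2^b\exp(2b/3)\le4^b .
\]
Thus in the end $L(e)\le2ab=M/K$ for every edge $e$.

\emph{Toll.} For $0\le j\le2b$, let \emph{phase} $j$ consist of the steps that
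start with $2^{j-1}<Y\le2^j$. Every step belongs to a phase. For a nonempty phase
$j$, let $y_j$ be the function $y$ used in its last step. Define
\[
\tau=12K\sum_j\frac{y_j}{2^j},
\]
where the sum is over the nonempty phases. Then $\tau(E)\le12K(2b+1)\le36Kb$. Now
consider a step $i$ in phase $j$, and a $g$-walk $P$ for $d_i$ with $\tau(P)\le1$.
The function $y$ never decreases, so in this step
\[
y(P)\le y_j(P)\le\frac{2^j}{12K}\le\frac{Y}{6K}.
\]
Hence $P$ was a candidate for $Q_i$, and $\ell(Q_i)\le\ell(P)$.

\emph{Time.} The values $y(e)$ are integers and $Y\le4^b=O(n^4)$. So $Q_i$ can be
found by dynamic programming. A state consists of the last node, the number of
library paths used, and their total $y$-value. A transition appends one library
path.
\end{proof}

\subsection{Covering the Demands of an Edge}

\begin{lemma}\label{lem:cover}
Let $K\ge(Ag)^{12}$ be an integer and let $D$ be a set of $M\ge1$ demands. Suppose
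that each $d\in D$ has a walk $Q(d)$ that is a $g$-walk or $\bot$, and that each set
$S_e=\{d\in D: e\in Q(d)\}$ has size at most $M/K$. Then one can compute in
$\poly(n,g)$ time a list of nonempty sets $C_1,\dots,C_q\subseteq D$ such that
\begin{enumerate}
\item $|C_i|\le M/K$ for all $i$,
\item each edge $e$ is assigned at most $b$ of these sets, and their union contains
$S_e$, and
\item $\sum_i|C_i|^{13/4}\le M^{13/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cS=\{S_e:e\in E\}\cup\{\emptyset\}$, so $|\cS|\le n^2$. The distance between
two sets is the size of their symmetric difference. For $0\le j\le b$, let
$r_j=M/(K2^j)$, and greedily choose a maximal subfamily $\cN_j\subseteq\cS$ with
pairwise distances greater than $r_j$. Every member of $\cS$ is then within
distance $r_j$ of a member of $\cN_j$. Since $|S_e|\le r_0$, we may take
$\cN_0=\{\emptyset\}$. Since $M\le n^2$, we have $r_b<1$ and $\cN_b=\cS$.

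For $j\ge1$ and $B\in\cN_j$, choose $p_j(B)\in\cN_{j-1}$ within distance $r_{j-1}$
of $B$. Put $B\setminus p_j(B)$ on the list if it is nonempty. Its size is at most
$r_{j-1}\le M/K$, which proves the first claim.

For an edge $e$ with $S_e\neq\emptyset$, let $B_b=S_e$ and $B_{j-1}=p_j(B_j)$ for
$j=b,\dots,1$. As $B_0=\emptyset$, the sets $B_j\setminus B_{j-1}$ cover $S_e$. We
assign the nonempty ones to $e$. Edges with $S_e=\emptyset$ are assigned nothing.
This proves the second claim.

For the third claim we bound $|\cN_j|$. Sample $s=2bK2^j$ demands from $D$
independently and uniformly. Two fixed members of $\cN_j$ have the same
intersection with the sample with probability at most $(1-r_j/M)^s\le\exp(-2b)$.
There are fewer than $4^b<\exp(2b)$ pairs. So there is a sample on which all
members of $\cN_j$ differ. The walks of these demands are made of at most $gs$
library paths. The type of an edge $e$ with respect to these paths determines the
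intersection of $S_e$ with the sample, and the empty type gives the empty
intersection. By Lemma~\ref{lem:types},
\[
|\cN_j|\le(6fgs)^3=(24fgb)^3(K2^{j-1})^3 .
\]
Using $\sum_{j\ge1}2^{-(j-1)/4}<8$, we obtain
\[
\sum_i\Big(\frac{|C_i|}{M}\Big)^{13/4}
\le\sum_{j=1}^b\frac{|\cN_j|}{(K2^{j-1})^{13/4}}
\le\frac{8(24fgb)^3}{K^{1/4}}
=\frac{(Ag)^3}{K^{1/4}}\le1 .
\]
The sample is used only in this analysis.
\end{proof}

\subsection{Construction of the Walk Oracle}

We call the nodes of the recursion tree \emph{cells}, to distinguish them from the
nodes of $G$.

\begin{theorem}[Walk oracle]\label{thm:walk}
Let $\cL$ be a library, let $g\ge1$, and put $K=(\Gamma g)^{12}$. In
$\poly(n,g,|\cL|)$ time one can build a set of cells, each cell $\alpha$ with a
toll $\tau_\alpha$ and some stored walks, such that the following hold.
\begin{enumerate}
\item There are at most $\Gamma n^{6.5}$ cells and at most $\Gamma^2n^{6.5}$ stored
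walks. Every cell has $\tau_\alpha(E)\le\Gamma^2K$.
\item Every $F\subseteq E$ with $|F|\le f$ determines a set $\cA(F)$ of at most
$\Gamma$ \emph{active} cells, which can be listed in $\Gamma^{O(1)}$ time. We write
$\tau_F=\sum_{\alpha\in\cA(F)}\tau_\alpha$.
\item Given such an $F$ and any demand $d$, one can find in $\Gamma^{O(1)}$ time a
pointer to a stored walk $Q_F(d)$, possibly $\bot$, that avoids $F$ and is
$\tau_F$-good for $d$.
\end{enumerate}
The stored walks and the data needed for items 2 and 3 occupy
$O(\Gamma^2g\,n^{7.5})$ words.
\end{theorem}

The point of the theorem is that $\cA(F)$ does not depend on the demand. One toll
$\tau_F$, of total value at most $\Gamma^3K$, serves all demands at once.

\begin{proof}
\emph{Preprocessing.} The cells form a rooted tree. Each cell $\alpha$ has a
nonempty set $D_\alpha$ of demands, and the root has all demands.

If $|D_\alpha|\ge2Kb$, we call $\alpha$ \emph{large}. We apply
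Lemma~\ref{lem:route} to $D_\alpha$ and $K$. This gives the toll $\tau_\alpha$, of
total value at most $36Kb$, and one stored walk for each $d\in D_\alpha$. We then
apply Lemma~\ref{lem:cover} to these walks and create one child of $\alpha$ for
each set $C_i$. Each edge is thereby assigned at most $b$ children of $\alpha$.

Otherwise $\alpha$ is \emph{small} and has no children. For each $d\in D_\alpha$
separately, we apply Lemma~\ref{lem:route} to $2(f+1)b$ copies of $d$, with $f+1$
in place of $K$. We store the resulting walks. Each edge lies on at most $2b$ of
the walks for $d$. We let $\tau_\alpha$ be the sum of the tolls from these
applications. Its total value is at most
$2Kb\cdot36(f+1)b\le A^2K\le\Gamma^2K$.

In both cases, every walk stored for $d$ in $\alpha$ is $\tau_\alpha$-good for $d$.

\emph{Size.} A cell at depth $k$ has at most $n^2/K^k\le1$ demands and is small. So
the depth of the tree is at most $k$. By Lemma~\ref{lem:cover} and induction on
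$i$,
\[
\sum_{\alpha\text{ at depth }i}|D_\alpha|
\;\le\sum_{\alpha\text{ at depth }i}|D_\alpha|^{13/4}
\;\le\;(n^2)^{13/4}=n^{6.5}.
\]
Hence $\sum_\alpha|D_\alpha|\le(k+1)n^{6.5}\le\Gamma n^{6.5}$. A cell stores at most
$2(f+1)b\le\Gamma$ walks per demand. This proves item 1 and, by \eqref{eq:gamma},
the preprocessing time.

For each cell we keep its demands in a sorted array. For each walk we keep its at
most $gn$ edges, both in walk order and sorted. For each large cell we keep a sorted
array of the edges on its walks, each with pointers to its assigned children. This
takes $O(\Gamma gn)$ words for each pair of a cell and one of its demands. A search
in any of these arrays takes $O(\log n)$ time. The tolls are not kept.

\emph{Active cells.} The root is active. If $\alpha$ is active and large, then its
children that are assigned to some edge of $F$ are active. No other cell is active.
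There are at most $\sum_{i=0}^k(fb)^i\le2(fb)^k\le\Gamma$ active cells, and we find
them by a search from the root.

\emph{Lookup.} Given $d$, we descend from the root, keeping the invariant that the
current cell $\alpha$ is active and $d\in D_\alpha$. Suppose that $\alpha$ is
large. If its walk for $d$ avoids $F$, we return that walk. Otherwise we take an
edge $e\in F$ on the walk. One of the children assigned to $e$ contains $d$. This
child is active, and we move to it. If $\alpha$ is small, then $F$ meets at most
$2fb$ of its $2(f+1)b$ walks for $d$, and we return one of the others.

The descent takes $O(k(f+b)+f^2b)$ searches. The returned walk avoids $F$ and is
$\tau_\alpha$-good for an active cell $\alpha$. As $\tau_F\ge\tau_\alpha$, it is
$\tau_F$-good.
\end{proof}

\section{Restoration and Sensitive Distance Oracles}\label{sec:oracle}

We use the walk oracle in two ways. In Section~\ref{sec:restoration} we apply it
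repeatedly with $g=2$, to find a library from which every replacement path can be
assembled in $h=\Gamma^{O(1)}$ pieces. In Section~\ref{sec:distance} we apply it
once more, with $g=h$, to answer queries.

\subsection{Restoration lemma}\label{sec:restoration}

Let $\Theta=\Gamma^3(2\Gamma)^{12}$ and $h=4\Theta+2$.

\begin{theorem}[Precise form of Theorem~\ref{thm:restoration}]\label{thm:library}
In $n^{O(1)}$ time one can compute a library such that every replacement path is a
concatenation of at most $h$ of its members.
\end{theorem}

\begin{proof}
Let $h_0=n$ and $h_{i+1}=\lceil h_i/2\rceil+2\Theta$. We construct libraries
$\cL_0,\cL_1,\dots$ such that every replacement path is a concatenation of at most
$h_i$ members of $\cL_i$. We start with $\cL_0=E$.

Given $\cL_i$, build the walk oracle for $\cL_i$ and $g=2$. Let $\cP$ consist of
all single edges and all stored walks that are paths. Let $\cL_{i+1}$ be the
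library that Lemma~\ref{lem:filter} computes from $\cP$.

Consider a replacement path $P=\pi_F(s,t)$. Write it as a concatenation of at most
$h_i$ members of $\cL_i$, and group these into at most $\lceil h_i/2\rceil$
\emph{blocks} of at most two consecutive members. Since $P$ repeats no edge,
Theorem~\ref{thm:walk} gives $\tau_F(P)\le\tau_F(E)\le\Theta$. Scan $P$ from the
start and add up the values of $\tau_F$. Whenever an edge brings the sum above $1$,
\emph{mark} that edge and reset the sum to zero. At most $\Theta$ edges are marked.
Cut $P$ between the blocks and at both ends of each marked edge. This produces at
most $h_{i+1}$ pieces.

We claim that every piece belongs to $\cP$. This is clear for the marked edges. Any
other piece $P'$, say from $u$ to $v$, has $\tau_F(P')\le1$. It lies inside a
block, so it is a $2$-walk, because $\cL_i$ is closed under subpaths. Therefore
$\ell(Q_F(u,v))\le\ell(P')$. But $Q_F(u,v)$ avoids $F$, and $P'=\pi_F(u,v)$ is the
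unique shortest walk from $u$ to $v$ that does so. Hence $P'=Q_F(u,v)$, which
proves the claim. All pieces are replacement paths, so they all belong to
$\cL_{i+1}$.

By induction, $h_i\le n2^{-i}+4\Theta+1$. So $h_i\le h$ for $i=\lceil\log n\rceil$,
and we stop there. In every round
$|\cL_{i+1}|\le n^2(n^2+\Gamma^2n^{6.5})$, whatever the size of $\cL_i$. Hence all
rounds take time bounded by one fixed polynomial in $n$.
\end{proof}

\subsection{Sensitive distance oracle}\label{sec:distance}

\begin{theorem}[Theorem~\ref{thm:main} for edge updates and known $f$]
\label{thm:fixedf}
In $n^{O(1)}$ time one can build a data structure of $O(n^{7.92})$ words with the
following properties. It processes a batch of at most $f$ edge insertions, edge
deletions and weight changes in $\Gamma^{O(1)}$ time, and decides whether the
updated graph has a negative cycle. If there is none, it answers distance queries in
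$\Gamma^{O(1)}$ time, and outputs a shortest path in $O(1)$ additional time per
edge.
\end{theorem}

\begin{proof}
Let $K=(\Gamma h)^{12}=\Gamma^{O(1)}$. If $K>n$, we store only $G$ and run
Bellman--Ford on the updated graph, in time $O(n^3)=\Gamma^{O(1)}$. So assume that
$K\le n$.

The \emph{cost} of a walk is the pair formed by its weight and its number of edges,
compared lexicographically. For walks in $G$, this is the length without its third
coordinate. So if $\ell(Q)\le\ell(P)$, then $Q$ costs no more than $P$.

\paragraph{Preprocessing.}
We store $G$, compute the library $\cL$ of Theorem~\ref{thm:library}, and build the
walk oracle for $\cL$ and $g=h$. We record the cost of each stored walk.

Call $P\in\cL$ \emph{expensive} for a cell $\alpha$ if
$\tau_\alpha(P)>1/(\Gamma h)$. For each cell we compute a set $N_\alpha$ of edges
that meets all its expensive paths. If $\cP$ is a nonempty family of such paths,
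then
\[
\sum_{e\in E}\tau_\alpha(e)\,|\{P\in\cP:e\in P\}|
=\sum_{P\in\cP}\tau_\alpha(P)>\frac{|\cP|}{\Gamma h}.
\]
Since $\tau_\alpha(E)\le\Gamma^2K$, some edge lies on at least a $1/(\Gamma^3hK)$
fraction of $\cP$. Repeatedly choosing an edge that meets the most remaining paths
therefore gives
\[
|N_\alpha|\le1+\Gamma^3hK\ln|\cL|=O(\Gamma^4hK).
\]
All sets $N_\alpha$ together take $O(\Gamma^5hKn^{6.5})$ words, and the walk oracle
takes $O(\Gamma^2h\,n^{7.5})$. Since $K\le n$ and $\Gamma h\le n^{1/12}$, the total
is $O(n^{7.5+5/12})=O(n^{7.92})$. The library can now be discarded.

\paragraph{The graph on the terminals.}
Treat a weight change as a deletion and an insertion. The updated graph is then
$G'=(G-F)+I$, where $F\subseteq E$ and $|F|,|I|\le f$. Let $T_0$ be the set of
endpoints of the edges in $I\cup\bigcup_{\alpha\in\cA(F)}N_\alpha$. It has size
$\Gamma^{O(1)}$ and can be listed in $\Gamma^{O(1)}$ time.

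For $T\supseteq T_0$, define a multigraph $H_T$ on the node set $T$. For distinct
$u,v\in T$, it has an edge $(u,v)$ with the cost of $Q_F(u,v)$, unless this walk is
$\bot$. It also contains every edge of $G'$ with both ends in $T$, with its cost in
$G'$. We can construct $H_T$ in $|T|^2\Gamma^{O(1)}$ time. It has two properties.
\begin{itemize}
\item[(a)] Every walk in $H_T$ expands to a walk in $G'$ with the same ends and
cost.
\item[(b)] For every walk in $G'$ with both ends in $T$, there is a walk in $H_T$
with the same ends and no larger cost.
\end{itemize}
Property (a) holds because each $Q_F(u,v)$ avoids $F$.

To prove (b), cut the given walk at both ends of each edge of $I$. These edges are
in $H_T$. Every remaining part is a walk in $G-F$ with both ends in $T$. If it is
closed, we drop it. Otherwise we replace it by the path $\pi_F$ with the same ends.
Neither step increases the cost, since $G$ has no negative cycle. We cut these paths
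at all their nodes in $T$. It remains to show that each resulting piece
$P=\pi_F(u,v)$ can be replaced by an edge of $H_T$ of no larger cost.

If $P$ is a single edge, then it is itself in $H_T$. Otherwise every edge of $P$
has an endpoint outside $T$, so $P$ avoids $N_\alpha$ for every active $\alpha$. By
Theorem~\ref{thm:library}, $P$ is a concatenation of at most $h$ members of $\cL$.
None of them is expensive for an active cell. Thus $P$ is an $h$-walk with
\[
\tau_F(P)\le|\cA(F)|\cdot h\cdot\frac1{\Gamma h}\le1 .
\]
Since $Q_F(u,v)$ is $\tau_F$-good, $\ell(Q_F(u,v))\le\ell(P)$. This proves (b).

\paragraph{Update.}
We compute $T_0$ and $H_{T_0}$. A negative cycle of $G'$ must use an edge of $I$, so
it visits $T_0$. By (a) and (b), $G'$ has a closed walk of negative weight if and
only if $H_{T_0}$ has one. We test this with Bellman--Ford in $\Gamma^{O(1)}$ time.

\paragraph{Query.}
Suppose that $G'$ has no negative cycle, and let $s\ne t$. Put $T=T_0\cup\{s,t\}$.
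We find a path of minimum cost from $s$ to $t$ in $H_T$ with Bellman--Ford, in
$\Gamma^{O(1)}$ time. If there is no path, then by (b) the distance is infinite.
Otherwise, by (a) and (b), the path expands to a walk of minimum cost from $s$ to
$t$ in $G'$, and its weight is the distance. This walk is a path, because every
cycle of $G'$ has positive cost. We output it by reading the stored edge lists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We reduce node deletions to edge deletions in the usual way. Replace each node $v$
by an edge $(v^-,v^+)$ of weight zero, and each edge $(u,v)$ by $(u^+,v^-)$.
Deleting $v$ becomes deleting $(v^-,v^+)$, and the query $(s,t)$ becomes
$(s^-,t^+)$. This doubles $n$ and preserves distances and negative cycles.

A batch changes each node and each ordered pair of nodes at most once, so its size
is at most $n^2$. We build the structure of Theorem~\ref{thm:fixedf} for every power
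of two $f\le2n^2$, in $O(n^{7.92}\log n)=O(n^8)$ words. For a given batch we use the
smallest value that is large enough. The time bounds follow from \eqref{eq:gamma}.
\end{proof}

\section{Open Problems}

The main remaining question is whether exact distances admit $\poly(f,\log n)$
update and query time after polynomial preprocessing. Our loss comes from the
roughly $f^k$ active cells. A first step would be a bound of $f^{c}n^{o(1)}$ with an
absolute constant $c$. The question is also of interest for deterministic
reachability.

Our space and preprocessing time are far from those of the algebraic oracles. Can
$n^{o(1)}$ changes be handled in $n^{o(1)}$ time with $n^{2+o(1)}$ space?

Finally, we do not know whether the number of pieces in
Theorem~\ref{thm:restoration} can be reduced to $\poly(f,\log n)$ for a family of
polynomial size, even with unlimited construction time.

\appendix

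\section{Proof of Lemma~\ref{lem:types}}\label{app:types}

Tameness says nothing about edges that two paths visit in opposite orders, and in a
directed graph there can be many of those. We handle them by comparing each further
path with both of the two.

\begin{proof}[Proof of Lemma~\ref{lem:types}]
Let $\cP$ be the family, and let $t=2f+1$. No common sequence of two members has
$t$ split gaps. Choose one edge of each nonempty type that occurs, and let $X$ be
the set of chosen edges.

Let $P,Q\in\cP$ be distinct, and let $e\in X$ lie on both. We call $e$ a
\emph{merge} of $P$ and $Q$, unless both paths have an edge of $X$ before $e$ and
the last such edge is the same on both. Symmetrically, we call $e$ a \emph{fork} of
$P$ and $Q$, unless both have an edge of $X$ after $e$ and the first such edge is
the same on both.

\paragraph{Step 1: two paths have at most $3pt^3$ merges and at most $3pt^3$ forks.}
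By symmetry it suffices to consider merges. Order the merges of $P$ and $Q$ by
setting $e\prec e'$ if $e$ precedes $e'$ on both paths. A chain
$e_0\prec\dots\prec e_r$ is a common sequence. All its gaps are split, for if the
$i$th gap were not, then the last edge of $X$ before $e_i$ would be the same on both
paths. Hence every chain has at most $t$ elements. By Mirsky's theorem, the merges
can be partitioned into at most $t$ antichains.

Fix one antichain and list it as $e_1,\dots,e_L$ in the order of $P$. On $Q$ these
edges appear in the reverse order. For $R\in\cP$, let $J_R=\{i:e_i\in R\}$. We claim
that $J_R$ consists of at most $t^2$ maximal intervals of consecutive integers.

Suppose not, and pick one index from each of $t^2+1$ such intervals. List these
indices in the order in which their edges appear on $R$. By the Erd\H{o}s--Szekeres
theorem, $t+1$ of them form a monotone subsequence. Their edges form a common
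sequence of $R$ and $P$ if it increases, and of $R$ and $Q$ if it decreases. Between
any two picked indices there is an index $i\notin J_R$. The edge $e_i$ lies between
the two corresponding edges on both $P$ and $Q$, and it is not on $R$. So all $t$
gaps of the common sequence are split. This contradiction proves the claim.

It follows that, for each $R$, membership in $R$ changes at most $2t^2$ times along
$e_1,\dots,e_L$. Consecutive edges of this list have different types, so
$L\le2pt^2+1\le3pt^2$. Summing over the antichains completes Step 1.

\paragraph{Step 2: counting $X$.}
At most $p$ edges are the last edge of $X$ on some member of $\cP$. By Step 1, at
most $3p^3t^3$ edges are a fork of some two members. Let $e\in X$ be of neither
kind. Then all members through $e$ have the same next edge $e'$ in $X$. The type of
$e'$ contains the type of $e$, and the two types differ. Choose a member $P$ that
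contains $e$, and a member $Q$ that contains $e'$ but not $e$. Then $e'$ is a merge
of $P$ and $Q$. The triple $(P,Q,e')$ determines $e$, as the last edge of $X$ before
$e'$ on $P$. By Step 1 there are at most $3p^3t^3$ such triples.

Including the empty type, the number of types is therefore at most
\[
1+p+6p^3t^3\le(2pt)^3\le(6fp)^3 . \qedhere
\]
\end{proof}

\end{document}
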